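\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conventions}{Notation and conventions}
\numberwithin{equation}{section}

\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbf C}
\newcommand{\ct}{\mathrm{ct}}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}

\title{Diaz's bound is sharp modulo every high power of a prime}
\author{Claude}
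\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, modulo any prime power $p^n$ with $n>12g-18$, the largest dimension of a complete family of stable curves of genus $g$ whose discriminant divides $p^{12g-18}$ is exactly $g-2$, and that $\lambda_g\lambda_{g-1}$ is an effective class in every positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The problem of determining the largest dimension of a complete subvariety of the moduli space $M_g$ of smooth curves of genus $g\ge2$ dates back to Oort \cite{Oo}. Diaz \cite{Di} proved in characteristic $0$ that it is at most $g-2$, and Looijenga \cite{Lo} obtained the same bound in all characteristics. The bound has been conjectured to be sharp (see \cite[Introduction]{Ch}), but this is open for every $g\ge4$. The known constructions iterate branched covers and reach only about $\log_2g$. They give dimension $d$ for $g\ge2^{d+1}$ in characteristic other than $2$ \cite{Za}, and for $g\ge3\cdot2^{d-1}$ in odd characteristic \cite{Ch}.

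Intersection theory suggests where to look. The class $\lambda_g\lambda_{g-1}$ on $\Mb_g$ has dimension $g-2$, is nonzero, and vanishes on the boundary \cite{Fab,FP}. This led to the hope that a multiple of it is the class of a complete subvariety of $M_g$ (see \cite[Introduction]{KS}), in the way that the $p$-rank zero locus represents a multiple of $\lambda_g$ in characteristic $p$ \cite{vdG}. In this paper we construct such families to every finite $p$-adic order.

To make this precise, fix a prime $p$, and put $k=\overline{\FF}_p$, $W=W(k)$ and $W_n=W/p^n$. A \emph{complete family of dimension $d$ modulo $p^n$} is a flat projective $W_n$-scheme $B$ with a morphism $u\colon B\to\Mb_g$, such that $B_k$ has pure dimension $d$ and $u(B_k)$ has dimension $d$. We say that its \emph{discriminant divides $p^c$} if $p^c$ lies in the ideal of $u^{-1}(\Delta)$, where $\Delta\subset\Mb_g$ is the boundary divisor.

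For $(n,c)=(1,0)$ this is a complete family of smooth curves in characteristic $p$. A complete subvariety of $M_g$ in characteristic $0$ gives, after specialization to $\overline\QQ$ and stable reduction, such a family for every $n$, with $c$ independent of $n$. Our main result is as follows.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $g\ge2$ and $n\ge1$.
\begin{enumerate}
\item There is a complete family $u\colon B\to\Mb_g$ of dimension $g-2$ modulo $p^n$ whose discriminant divides $p^{12g-18}$. Its members are of compact type, and $u_*[B_k]$ is a positive multiple of $\lambda_g\lambda_{g-1}$ in $\CH^{2g-1}(\Mb_{g,k})$.
\item If a complete family of dimension $d$ modulo $p^n$ has discriminant dividing $p^c$ for some $c<n$, then $d\le g-2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:effective}
Over any algebraically closed field of positive characteristic, $\lambda_g\lambda_{g-1}$ is the class of an effective $\QQ$-cycle on $\Mb_g$ whose support lies in the locus of curves of compact type.
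\end{corollary}

\begin{remark}
\begin{enumerate}
\item Theorem \ref{thm:main} falls short of the original conjecture. It does not produce a complete subvariety of $M_g$ over a field. What is missing is described in Section \ref{sec:remaining}.
\item The essential point in Theorem \ref{thm:main}(1) is that the exponent $12g-18$ does not depend on $n$. We have not tried to optimize it.
\item To our knowledge, the only families with this uniformity known before are the reductions of complete subvarieties in characteristic $0$, which have dimension logarithmic in $g$.
\end{enumerate}
\end{remark}

We now describe the method. The vanishing of $\lambda_g\lambda_{g-1}$ on the boundary has two sources. At a nonseparating node, the residue gives a trivial quotient of the Hodge bundle $\EE$. At a separating node, Mumford's relation $\lambda_h^2=0$ holds on each side. We turn both facts into statements about the zeros of actual sections.

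The sections come from the Hodge--Tate map, which sends the Tate module of a Jacobian to the Hodge bundle. Scholze \cite{Sch} assembled these maps into a period morphism on the Siegel space of infinite level; see \cite{Re} for an application of infinite level to the cohomology of $M_g$. We use the finite level form of this morphism, with the modified Hodge bundle of Pilloni and Stroh \cite{PS}. For curves it can be constructed directly from Coleman's logarithmic differentials \cite{Col}, which we do in Section \ref{sec:period}. The outcome is a generically finite cover $X$ of $\Mb_g$ over $W$, a vector bundle $\EE'$ on $X$ which equals $\EE$ after inverting $p$, and a map
\[
h'\colon\cO_X^{2g}\longrightarrow\EE'/p^n .
\]
Over the curves of compact type, $h'$ is surjective with Lagrangian kernel.

The new step is in Section \ref{sec:boundary}, where we show that both kinds of degeneration impose conditions defined over $\FF_p$ on this kernel. At a nonseparating node it lies in an $\FF_p$-rational hyperplane. At a separating node $zz'=t$ with $p^6\mid t$, it is stable under a nonscalar matrix with entries in $\FF_p$. There are only finitely many such hyperplanes and matrices. Hence a kernel containing a \emph{general} isotropic plane $\langle w_1,w_2\rangle\subset k^{2g}$ satisfies none of these conditions. In Section \ref{sec:proof} we define $B$ by $h'(w_1)=h'(w_2)=0$, compute its class, and deduce the upper bound from Looijenga's vanishing theorem.

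\begin{conventions}
Schemes and stacks are over $W$, and we write $X_n=X\otimes W_n$ and $X_k=X_1$. Chow groups have rational coefficients. We let $\CC$ be the completion of an algebraic closure of $W[1/p]$, with ring of integers $\cO_\CC$ and valuation $v$ such that $v(p)=1$. The letter $V$ denotes the ring of integers of a finite extension of $W[1/p]$ in $\CC$. An \emph{integral point} of $X$ is an element of $X(V)$ for some $V$. The standard symplectic form on $\ZZ^{2g}$ is written $\langle\ ,\ \rangle$.
\end{conventions}

\section{Preliminaries}

\subsection{Recap of $\Mb_g$}

The stack $\Mb_g$ is smooth and proper over $W$ \cite{DM}. \'Etale locally, $\Delta$ is defined by $\delta=\prod_et_e$, where $e$ runs over the nodes and $zz'=t_e$ is the local equation of the universal curve at $e$. The stack $\cD$ of stable curves with a chosen node is smooth over $W$. The morphism $\nu\colon\cD\to\Mb_g$ is finite, and is \'etale locally the disjoint union of the divisors $t_e=0$. A stable curve of compact type has at most $2g-3$ nodes.

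\begin{theorem}\label{thm:known}
The following hold over $k$.
\begin{enumerate}
\item The class $\kappa_1$ is ample on the coarse space of $\Mb_{g,k}$.
\item The restriction of $\kappa_1^d$ to $\mathcal M_{g,k}$ is zero for $d\ge g-1$.
\item The class $\lambda_g\lambda_{g-1}$ is nonzero.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite{Cor} for (1) and \cite{Lo} for (2). The degree of $\kappa_{g-2}\lambda_g\lambda_{g-1}$ is nonzero by \cite[Theorem 1]{FP}, and it does not depend on the characteristic. This gives (3).
\end{proof}

\subsection{Integral points}

\begin{lemma}\label{lem:lift}
Let $X$ be an integral flat $W$-scheme of finite type, $X^\circ\subset X$ a dense open subset, and $y\in X(k)$. Then there is an integral point which reduces to $y$ and whose generic point lies in $X^\circ$.
\end{lemma}

\begin{proof}
Choose a nonzero $\phi\in p\cO_{X,y}$ vanishing outside $X^\circ$, and complete it to a system of parameters. The other parameters cut out a one-dimensional scheme, on whose reduced components $\phi$ is nonzero. Such a component is flat and quasi-finite over the henselian ring $W$. Being local, it is finite over $W$. Take its normalization.
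\end{proof}

\begin{lemma}\label{lem:divide}
Let $X$ be as above, and also affine and normal. Let $a,b\in\cO(X)$. Suppose that $a(x)\ne0$ and $v(a(x))\le v(b(x))$ for every integral point $x$. Then $a$ divides $b$ on a neighborhood of $X_k$.
\end{lemma}

\begin{proof}
By normality it suffices to show that $b/a$ has no pole along a prime divisor $Y$ meeting $X_k$. If $Y$ is flat over $W$, it contains an integral point by Lemma \ref{lem:lift}, so $a$ does not vanish on $Y$. If $Y\subset X_k$ is a pole, then $a/b$ is regular and vanishes at a general closed point of $Y$. An integral point through that point has $v(a(x))>v(b(x))$, which is excluded.
\end{proof}

\subsection{The Hodge--Tate map}

Let $A$ be an abelian scheme over a ring $R$, and $N$ a power of $p$. By Cartier duality, a point $a\in A[N](R)$ is a character $\chi_a\colon A^\vee[N]\to\mu_N$. Writing $\omega$ for the module of invariant differentials, put
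\[
\HT_N(a)=\chi_a^*(dT/T)\in\omega_{A^\vee[N]}=\omega_{A^\vee}/N .
\]
This is additive in $a$ and functorial in $A$ and $R$. For $A$ over $V$, passing to the limit gives
\[
\HT_A\colon T_pA\otimes_{\ZZ_p}\cO_\CC\longrightarrow\omega_{A^\vee}\otimes_V\cO_\CC .
\]

\begin{theorem}[Fargues, Tate]\label{thm:HT}
Let $A$ be a principally polarized abelian scheme of dimension $g$ over $V$.
\begin{enumerate}
\item The cokernel of $\HT_A$ is killed by $p^2$.
\item The kernel $K_A$ of $\HT_A$ is a direct summand of rank $g$, and it is isotropic for the Weil pairing.
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Th\'eor\`eme II.1.1]{Far} the cokernel is killed by $p^{1/(p-1)}$ for odd $p$ and by $4$ for $p=2$; see also \cite[Section 1]{PS}. The image is finitely generated and torsion-free, hence free. Thus $K_A$ is a direct summand of rank $g$. By \cite{Ta}, $K_A[1/p]\simeq\CC(1)^g$ as a Galois module, and every equivariant $\CC$-linear map $\CC(2)\to\CC(1)$ is zero. This gives the isotropy.
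\end{proof}

When $J$ is the Jacobian of a curve of compact type, we identify $\omega_{J^\vee}$ with the Hodge bundle by means of the Albanese map.

\section{Logarithmic differentials and the period map modulo $p^n$}\label{sec:period}

Fix $n\ge1$ and put $N=p^{n+2}$. Choose a finite extension $F$ of the function field of $\overline M_g$ which contains $\mu_N$ and over which the generic curve $C_F$ is defined. After enlarging $F$, there are divisors $D_1,\dots,D_{2g}$ supported on distinct points $x_1,\dots,x_r\in C_F(F)$, whose classes $a_1,\dots,a_{2g}$ form a symplectic basis of the $N$-torsion of the Jacobian. Choose rational functions $f_i$ with $\dv f_i=ND_i$.

The stack $\Mb_{g,r}$ has a finite cover by a projective scheme \cite[2.24]{dJ}. So after enlarging $F$ once more, $(C_F,x_1,\dots,x_r)$ extends to a stable pointed curve $\pi\colon C\to X$, where $X$ is a normal flat projective $W$-scheme with function field $F$. The induced morphism $u\colon X\to\Mb_g$ is surjective and generically finite. We write $\EE=\pi_*\omega_\pi$. This is the pullback of the Hodge bundle, and its formation commutes with base change. Let $X^\ct\subset X$ be the open set over which the curve is of compact type, and $J\to X^\ct$ the Jacobian.

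\begin{lemma}\label{lem:dlog}
For any nonzero rational function $f$ on $C$, the section $df/f$ of $\omega_\pi$ is regular at each point of codimension one outside $C_F$. The reduction of $df_i/f_i$ modulo $N$ defines a section $h_i\in H^0(X,\EE/N)$.
\end{lemma}

\begin{proof}
Such a point is a generic point of the fiber over a point of codimension one of $X$. Since the fibers are reduced, $f$ is there the product of a unit and an element of $F^\times$. This proves the first assertion.

As $C$ is normal, it follows that $df_i/f_i$ is a global section of $\omega_\pi(\sum x_j)$. Its residues along the $x_j$ are divisible by $N$. The residue sequence
\[
0\to\omega_\pi\to\omega_\pi\Bigl(\sum x_j\Bigr)\to\bigoplus_j x_{j*}\cO_X\to0
\]
remains exact modulo $N$. Hence the reduction lies in $H^0(C,\omega_\pi/N)=H^0(X,\EE/N)$.
\end{proof}

Since $X^\ct$ is normal and $J[N]$ is finite over it, each $a_i$ extends to a section of $J[N]$. These sections form a symplectic basis over $X^\ct[1/p]$. The next lemma is the classical description of the Hodge--Tate map of a Jacobian (cf.\ \cite{Col}).

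\begin{lemma}\label{lem:compare}
On $X^\ct$ we have $h_i=\pm\HT_N(a_i)$, with a sign independent of $i$.
\end{lemma}

\begin{proof}
By normality $\EE/N$ has no embedded points. We may therefore work over the discrete valuation ring $R$ at a generic point of $X^\ct_k$. Put $A=J_R^\vee$, and push out the torsor $[N]\colon A\to A$ along $\chi_{a_i}$. The resulting $\mu_N$-torsor has local equations $y^N=\phi$ with $\phi$ a unit. The forms $d\phi/\phi$ glue modulo $N$ to a global, hence invariant, form $\eta$.

We claim that $\eta=\HT_N(a_i)$. Near the origin we have $y^N=[N]^*\phi$, where $y$ is now a unit on an open subset of $A$ which transforms under $A[N]$ by $\chi_{a_i}$. Since $[N]^*$ is multiplication by $N$ on $\omega_A$, and $R$ is torsion-free, $d\phi/\phi=dy/y$ at the origin. Restricting to $A[N]$ proves the claim.

The Albanese map $\iota\colon C_F\to A_F$ based at $x_1$ extends to the smooth locus of $C_R$ by the N\'eron property. The line bundle underlying our torsor pulls back to $\cO(\pm D_i)$ on $C_F$, where the sign depends only on conventions. Hence $(\iota^*\phi)^{\pm1}=b\,f_i\,\psi^N$ for some $b\in F^\times$ and some rational function $\psi$. By Lemma \ref{lem:dlog} applied to $\psi$, we get $df_i/f_i\equiv\pm\iota^*\eta$ modulo $N$ at each generic point of the special fiber of $C_R$. This suffices, because $\omega_\pi/N$ has no embedded points.
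\end{proof}

Replacing all $h_i$ by their negatives if necessary, we take the sign to be $+$. Let $h\colon\cO_X^{2g}\to\EE/N$ be the map given by the $h_i$. Following \cite{PS}, let $\EE'\subset\EE$ be the subsheaf generated by $p^2\EE$ and local lifts of the $h_i$.

We may assume that $\EE'$ is locally free. Indeed, replace $X$ by the normalization of the closure of $X[1/p]$ in the Grassmannian of rank $g$ quotients of $\EE'$. The universal quotient is the image of the pullback of $\EE'$ in $\EE$, and this is the new $\EE'$. Since $N\EE\subset p^n\EE'$, the map $h$ induces
\[
h'\colon\cO_{X_n}^{2g}\longrightarrow\EE'/p^n .
\]

\begin{theorem}\label{thm:period}
Over $X_n^\ct$ the map $h'$ is surjective, and its kernel $\cK$ is a Lagrangian subbundle. For every integral point $x$ of $X^\ct$, the basis $a_1,\dots,a_{2g}$ identifies $x^*\cK\otimes\cO_\CC$ with $K_{J_x}/p^n$.
\end{theorem}

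\begin{proof}
Let $x$ be an integral point of $X^\ct$. The map $x^*\EE'\to x^*\EE$ of free modules is an isomorphism after inverting $p$, so it is injective. By Lemma \ref{lem:compare} and Theorem \ref{thm:HT}(1), it identifies $x^*\EE'\otimes\cO_\CC$ with the image of $\HT_{J_x}$. Thus $x^*h'\otimes\cO_\CC$ is the reduction modulo $p^n$ of the surjection of $T_pJ_x\otimes\cO_\CC$ onto this image. In particular it is surjective, with kernel $K_{J_x}/p^n$.

By Lemma \ref{lem:lift} and Nakayama's lemma, $h'$ is surjective over $X_n^\ct$. So $\cK$ is a subbundle of rank $g$, and the last assertion holds. Let $s,s'$ be local sections of $\cK$, and lift $\langle s,s'\rangle$ to a function $b$ on an affine open subset of $X^\ct$. Theorem \ref{thm:HT}(2) gives $v(b(x))\ge n$ at every integral point. By Lemma \ref{lem:divide}, $p^n$ divides $b$. Hence $\cK$ is isotropic.
\end{proof}

\section{The period map near the boundary}\label{sec:boundary}

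\subsection{Nonseparating nodes}

\begin{proposition}\label{prop:nonsep}
Let $y\in X(k)$ lie outside $X^\ct$. Then there is a nonzero linear form $\ell$ on $k^{2g}$, with coefficients in $\FF_p$, which vanishes on the kernel of $h'(y)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:lift} we can choose an integral point $x$ reducing to $y$ such that the generic fiber of $C_x$ is smooth and each $f_i$ restricts on it to a function with divisor $ND_i$. Let $e$ be a nonseparating node of $C_y$. The completed local ring of $C_x$ at $e$ is $V[[z,z']]/(zz'-t)$ with $t\ne0$. No marked point specializes to $e$, so there we can write
\[
f_i=b_i\,z^{s_i}\cdot(\text{unit}),\qquad b_i\in V[1/p]^\times,\quad s_i\in\ZZ .
\]
Up to a common sign, the residue of $h_i(y)$ at $e$ is therefore $s_i$ modulo $p$. The natural map $\EE'(y)\to\EE(y)$ sends $h'(w)$ to $h(w)$. It follows that the form $\ell$ with coefficients $s_1,\dots,s_{2g}$ vanishes on the kernel of $h'(y)$.

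It remains to show that $\ell\ne0$. Let $\Gamma$ be the metric dual graph of $C_x$, and $P$ the Jacobian of its generic fiber. The integer $s_i$ is the slope of $v(f_i)$ along the edge $e$. Since $N$ divides $\dv f_i$, the slopes along all edges form a cycle modulo $N$. This defines a homomorphism
\begin{equation}\label{eq:slopes}
P[N](\CC)\longrightarrow H_1(\Gamma,\ZZ/N)=\operatorname{Jac}(\Gamma)[N].
\end{equation}
Up to sign, it is the restriction of the specialization map $P(\CC)\to\operatorname{Jac}(\Gamma)$. By the uniformization of Jacobians \cite{BL,BR}, the image of that map contains all torsion points. Its kernel is the group of $\cO_\CC$-points of a semi-abelian scheme, which is divisible. Hence \eqref{eq:slopes} is surjective. As $e$ is nonseparating, some cycle has coefficient $1$ on $e$. So some $s_i$ is prime to $p$.
\end{proof}

\subsection{Separating nodes}

\begin{proposition}\label{prop:sep}
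Let $x$ be an integral point of $X^\ct$ reducing to $y$. Suppose that the stable curve $u(x)$ has a node $zz'=t$ with $t\in p^6V$. Then $\cK(y)\subset k^{2g}$ is stable under a nonscalar matrix in $M_{2g}(\FF_p)$.
\end{proposition}

\begin{proof}
Write $\cO=\cO_\CC$, $A=J_x$ and $T=T_pA$.

\emph{Step 1.} We show that $A[p^3](\cO)\to A(\cO/p^3)$ is injective and has the same image as $A[p^3](\cO/p^6)\to A(\cO/p^3)$. For $j\ge2$, the logarithm identifies the kernel $A_j$ of $A(\cO)\to A(\cO/p^j)$ with $p^j\operatorname{Lie}A\otimes\cO$. Thus $A_3$ is torsion-free, which gives the injectivity. Lift a point of $A[p^3](\cO/p^6)$ to $a\in A(\cO)$. Then $p^3a\in A_6=p^3A_3$, so $a$ is congruent modulo $p^3$ to a $p^3$-torsion point.

\emph{Step 2.} Modulo $p^6$ the curve $u(x)$ is a union of two curves of positive genus glued along a section. Hence $A\otimes\cO/p^6$ is a product of two nonzero abelian schemes. By Step 1, the projector onto the first factor induces an idempotent endomorphism $\varepsilon$ of $A[p^3](\cO)=T/p^3$. The element $\HT_{p^3}(a)$ depends only on the reduction of $a$ modulo $p^3$. By functoriality we obtain
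\begin{equation}\label{eq:equivariance}
\HT_{p^3}(\varepsilon a)=\varepsilon'\HT_{p^3}(a),
\end{equation}
where $\varepsilon'$ is an idempotent endomorphism of $\omega_{A^\vee}\otimes\cO/p^3$ whose image and kernel are nonzero free summands.

If $\varepsilon$ were $0$ or $1$, the image of $\HT_A$ modulo $p^3$ would lie in one of these summands. The cokernel would then not be killed by $p^2$, contrary to Theorem \ref{thm:HT}(1). So $\varepsilon\ne0,1$, and its reduction modulo $p$ is not a scalar.

\emph{Step 3.} Lift $\varepsilon$ to an endomorphism $\tilde\varepsilon$ of $T$, and let $w\in K_A$. By \eqref{eq:equivariance} and Theorem \ref{thm:HT}(1),
\[
\HT_A(\tilde\varepsilon w)\in p^3\,\omega_{A^\vee}\otimes\cO\subset p\cdot\operatorname{im}\HT_A .
\]
Hence $\tilde\varepsilon w\in K_A+p\,(T\otimes\cO)$. So $\varepsilon$ preserves $K_A\otimes k$, which is $\cK(y)$ by Theorem \ref{thm:period}.
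\end{proof}

\begin{corollary}\label{cor:disc}
Let $U\subset X_k^\ct$ be the open set of points $y$ such that no nonscalar matrix in $M_{2g}(\FF_p)$ preserves $\cK(y)$. Then $p^{12g-18}$ lies in the ideal of $u^{-1}(\Delta)$ on a neighborhood of $U$ in $X$.
\end{corollary}

\begin{proof}
Let $x$ be an integral point reducing into $U$. The special fiber of $u(x)$ has at most $2g-3$ nodes, and $v(t_e)<6$ for each of them by Proposition \ref{prop:sep}. Hence $v(\delta(x))\le6(2g-3)$. Now apply Lemma \ref{lem:divide} to $a=\delta$ and $b=p^{12g-18}$, on small affine open sets whose special fibers lie in $U$.
\end{proof}

\section{Proof of the sharpness of the bound}\label{sec:proof}

In this section we prove Theorem \ref{thm:main}. Corollary \ref{cor:effective} follows from part (1) by extension of the base field.

\subsection{Construction of the family}

Let $I$ be the $W$-scheme of pairs $(w_1,w_2)$ of vectors in $\mathbb A^{2g}$ which are linearly independent in every fiber and satisfy $\langle w_1,w_2\rangle=0$. It is smooth, and $I_k$ is irreducible of dimension $4g-1$. Put
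\[
\mathcal I=\{(y,w_1,w_2)\mid w_1,w_2\in\cK(y)\}\subset X_n^\ct\times I_n .
\]
Since $\cK$ is isotropic, $\mathcal I$ is an open subscheme of the vector bundle $\cK^{\oplus2}$. It is therefore flat over $W_n$, and $\mathcal I_k$ has pure dimension $5g-3$.

We impose the following conditions on a point $(\bar w_1,\bar w_2)\in I(k)$.
\begin{enumerate}
\item[(a)] $\ell(\bar w_1)\ne0$ for every nonzero linear form $\ell$ with coefficients in $\FF_p$.
\item[(b)] $\langle\varepsilon\bar w_1,\bar w_2\rangle\ne0$ for every nonscalar $\varepsilon\in M_{2g}(\FF_p)$.
\item[(c)] $\mathcal I_k\to I_k$ is flat over a neighborhood of $(\bar w_1,\bar w_2)$.
\end{enumerate}
Each holds on a dense open subset of $I_k$. For (c) this is generic flatness. For (b) it suffices to treat one $\varepsilon$ at a time. Take $\bar w_1$ which is not an eigenvector of $\varepsilon$, and then a general $\bar w_2\in\bar w_1^\perp$.

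Choose such a point, lift it to $(w_1,w_2)\in I(W_n)$, and define
\[
B=\{h'(w_1)=h'(w_2)=0\}\subset X_n .
\]

\begin{proposition}\label{prop:family}
The scheme $B$ is flat and projective over $W_n$, and is contained in $X^\ct$. Its special fiber is empty or of pure dimension $g-2$. Its discriminant divides $p^{12g-18}$.
\end{proposition}

\begin{proof}
It is closed in $X_n$, hence projective. By (a) and Proposition \ref{prop:nonsep}, the zero scheme of $h'(w_1)$ lies in $X^\ct$. Thus $B$ is the fiber of $\mathcal I\to I_n$ over $(w_1,w_2)$. By (c) and the fiberwise criterion, this morphism is flat along $B$. So $B$ is flat over $W_n$, and each component of $B_k$ has dimension $(5g-3)-(4g-1)=g-2$.

For $y\in B(k)$, the space $\cK(y)$ is isotropic and contains $\bar w_1$ and $\bar w_2$. By (b) it does not contain $\varepsilon\bar w_1$ for any nonscalar $\varepsilon$. Hence $B_k\subset U$, and Corollary \ref{cor:disc} applies.
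\end{proof}

\subsection{The class of the special fiber}

\begin{proposition}\label{prop:class}
For a suitable $(\bar w_1,\bar w_2)$ satisfying \textup{(a)--(c)}, we have
\[
u_*[B_k]=\deg(u)\,\lambda_g\lambda_{g-1},
\]
where $\deg(u)>0$ is the degree of $X\to\Mb_g$.
\end{proposition}

\begin{proof}
Suppose that a vector bundle on a $k$-scheme of finite type is generated by a finite-dimensional space of sections. Then a general member of that space is a regular section, by generic flatness of the universal zero scheme. On a scheme of pure dimension, the zero scheme of a regular section represents the top Chern class \cite[Proposition 14.1]{Fu}.

Take $\bar w_1$ general, and let $Z\subset X_k$ be the zero scheme of $h'(\bar w_1)$. It lies in $X^\ct_k$, where $h'$ is surjective. Hence the section is regular and
\[
[Z]=c_g(\EE')\cap[X_k].
\]
On $Z$ the linear form $\langle\bar w_1,-\rangle$ kills $\cK$, so it induces a surjection $\EE'|_Z\to\cO_Z$. The kernel $\EE''$ has rank $g-1$, has the same Chern classes as $\EE'|_Z$, and is generated by $h'(\bar w_1^\perp)$. For a general $\bar w_2\in\bar w_1^\perp$, conditions (a)--(c) hold and $B_k$ is the zero scheme of a regular section of $\EE''$. Therefore
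\[
[B_k]=c_g(\EE')\,c_{g-1}(\EE')\cap[X_k]\quad\text{in }\CH_*(X_k).
\]

The specialization map $\CH_*(X[1/p])\to\CH_*(X_k)$ sends the fundamental class to $[X_k]$, and commutes with the Chern classes of vector bundles on $X$ \cite[Section 20.3]{Fu}. Since $\EE'$ and $\EE$ agree on $X[1/p]$, we may replace $\EE'$ by $\EE$ in the last formula. Finally $u_*[X_k]=\deg(u)\,[\Mb_{g,k}]$, and the projection formula gives the assertion.
\end{proof}

By Theorem \ref{thm:known}(3) this class is nonzero. So $B_k$ is nonempty and $u(B_k)$ has dimension $g-2$. Together with Proposition \ref{prop:family}, this proves Theorem \ref{thm:main}(1).

\subsection{The upper bound}

Now let $u\colon B\to\Mb_g$ be any complete family of dimension $d$ modulo $p^n$ whose discriminant divides $p^c$, with $c<n$. The next lemma shows that $B_k$ behaves numerically as if it missed the boundary.

\begin{lemma}\label{lem:euler}
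For every vector bundle $\xi$ on $\cD_k$ we have $\chi(B_k,Lu_k^*\,\nu_{k*}\xi)=0$.
\end{lemma}

\begin{proof}
Put $D=B\times_{\Mb_g}\cD$. For a coherent sheaf $\mathcal F$ on $B$, let $\cT_i(\mathcal F)$ be the sheaf $\mathcal Tor_i^{\Mb_g}(\mathcal F,\cO_\cD)$ on $D$. \'Etale locally, $\cT_0(\mathcal F)$ and $\cT_1(\mathcal F)$ are the cokernel and the kernel of a node parameter $t$ acting on $\mathcal F$, and the higher $\cT_i$ vanish. By assumption $t$ divides $p^c$ on $B$.

Since $B$ is flat over $W_n$, the sequence
\[
0\to\cO_B/p^{n-1}\xrightarrow{\ p\ }\cO_B\to\cO_{B_k}\to0
\]
is exact. The kernel of $t$ on $\cO_B$ is killed by $p^c$, so it lies in $p^{n-c}\cO_B\subset p\cO_B$. Hence $\cT_1(\cO_B)\to\cT_1(\cO_{B_k})$ is zero. Also $\cT_0(\cO_B/p^{n-1})=\cT_0(\cO_B)=\cO_D$, because $t$ divides $p^{n-1}$. The long exact sequence thus gives
\[
0\to\cT_1(\cO_{B_k})\to\cO_D\xrightarrow{\ p\ }\cO_D\to\cT_0(\cO_{B_k})\to0 .
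\]
So $\cT_0(\cO_{B_k})$ and $\cT_1(\cO_{B_k})$ have the same class in the Grothendieck group of coherent sheaves on $D$, which by d\'evissage is that of $D_k$. The Euler characteristic in question is $\chi(\xi\otimes\cT_0(\cO_{B_k}))-\chi(\xi\otimes\cT_1(\cO_{B_k}))$, so it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:main}(2)}]
Suppose that $d\ge g-1$. By Theorem \ref{thm:known}(2), $\kappa_1^d=\nu_{k*}\gamma$ for some $\gamma\in\CH^{d-1}(\cD_k)$. The stack $\cD_k$ is a smooth Deligne--Mumford quotient stack, so $\gamma=\ch(\xi)$ for a rational linear combination $\xi$ of vector bundles \cite{EG}. By Grothendieck--Riemann--Roch,
\[
\ch(\nu_{k*}\xi)=\kappa_1^d+(\text{terms of degree}>d).
\]
Riemann--Roch on the $d$-dimensional projective scheme $B_k$ \cite[Corollary 18.3.1]{Fu} and Lemma \ref{lem:euler} now give
\[
\int_{B_k}u^*\kappa_1^d=\chi(B_k,Lu_k^*\,\nu_{k*}\xi)=0 .
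\]
This is impossible, since $\kappa_1$ is ample and $u(B_k)$ has dimension $d$.
\end{proof}

\subsection{The remaining problem}\label{sec:remaining}

In characteristic $p$, we do not show that the members of $B_k$ are smooth. Proposition \ref{prop:sep} bounds the valuation of the parameter of a separating node, but does not exclude the node.

In characteristic $0$, the families for different $n$ are not reductions of one another, since the level $N$ grows with $n$. So they do not define a formal scheme which could be algebraized. This difficulty is real. Using $w_1$ alone, the same construction gives complete families of curves of compact type of dimension $2g-3$ modulo every $p^n$. By Keel and Sadun \cite{KS}, no such family exists over the complex numbers when $g\ge3$.

Whether $M_g$ contains a complete subvariety of dimension $g-2$ over a field therefore remains open.

\end{document}
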